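\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{parskip}

\def\Diff{\operatorname{Diff}}
\def\Aut{\operatorname{Aut}}
\def\Id{\operatorname{Id}}
\def\Int{\operatorname{int}}
\def\dist{\operatorname{dist}}
\def\dv{\operatorname{div}}
\def\G{\mathcal G}
\def\A{\mathcal A}
\def\F{\mathbb F}
\def\E{\mathbb E}
\def\T{\mathbb T}
\def\R{\mathbf R}
\def\Z{\mathbf Z}
\def\e{\varepsilon}
\def\g{\gamma}
\def\s{\sigma}

\newtheorem{thm*}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}

\begin{document}

\title[Displacement and $L^p$-metrics]{Displacement, quasi-morphisms and $L^p$-metrics on groups of volume-preserving diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact connected oriented Riemannian manifold of dimension at least three and let $1\le p<\infty$. We prove that the $L^p$-metric on $\Diff_0(M,\mu)$ is bi-Lipschitz equivalent to the $L^p$-norm of the displacement in the universal cover, with equality for $p=1$. For every $p$ it equals the distance defined by Brenier's generalized flows. It follows that every Lipschitz homogeneous quasi-morphism on $\Diff_0(M,\mu)$ is induced from $\pi_1(M)$, and that the $L^p$-diameter is finite if and only if $\pi_1(M)$ is finite.
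\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The $L^p$-metric}

Throughout, $M$ is a compact connected oriented Riemannian $n$-manifold with volume form $\mu$ and fundamental group $\Gamma$, and $1\le p<\infty$. An \emph{isotopy} is a smooth path $\{g_t\}$ of $\mu$-preserving diffeomorphisms which starts at $\Id$ and is the identity near $\partial M$. The end points of isotopies form the group $\Diff_0(M,\mu)$. Put
$$
\|g\|_p:=\inf_{g_1=g}\int_0^1\Big(\int_M|\dot g_t|^p\mu\Big)^{1/p}dt,\qquad {\bf d}_p(g,h):=\|gh^{-1}\|_p .
$$

Many lower bounds for this metric are known. Eliashberg and Ratiu \cite{ER}, Brandenbursky and K\k{e}dra \cite{BK} and Marcinkowski \cite{Ma} proved that it is unbounded under various assumptions on $\Gamma$. Brandenbursky \cite{B} bounded it from below by quasi-morphisms. For surfaces see \cite{BMS} and the references there.

The upper bounds known to us concern the cube of dimension $n\ge3$. Shnirelman \cite{Sh1,Sh2} proved that there the $L^2$-diameter is finite and that ${\bf d}_2$ is at most a multiple of a power of the $L^2$-distance between maps. Schiffer and Zizza \cite{SZ} obtained the optimal power $1$. We determine the metric on every manifold of dimension at least three.

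\subsection{Displacement, generalized flows and quasi-morphisms}

Let $(\widetilde M,d)$ be the Riemannian universal cover. Lift each isotopy to $\widetilde M$, starting at $\Id$. The end points form a group $\G$, on which the formula above again defines a norm. The kernel $Z$ of $\G\to\Diff_0(M,\mu)$ is a central subgroup of $\Gamma$, and the norm of a diffeomorphism is the infimum of the norms of its lifts. If $\partial M\ne\emptyset$ or $\Gamma$ has trivial center, then $\G=\Diff_0(M,\mu)$.

For $g\in\G$ the function $d(x,gx)$ descends to $M$. The \emph{displacement} of $g$ is
$$
D_p(g):=\Big(\int_M d(x,gx)^p\mu\Big)^{1/p}.
$$
Minkowski's inequality gives $D_p(g)\le\|g\|_p$.

Normalize $\mu$ to have mass one. Following Brenier \cite{Br}, a \emph{generalized flow} is a random absolutely continuous path $\{X_t\}_{t\in[0,1]}$ in $\widetilde M$ such that the projection of each $X_t$ to $M$ has law $\mu$. Its \emph{length} is $\int_0^1(\E|\dot X_t|^p)^{1/p}dt$. It \emph{represents} $g\in\G$ if $X_1=gX_0$ almost surely.

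Let $\phi$ be a homogeneous quasi-morphism on $\Gamma/Z$. Close up the trajectory $g_t(x)$ by paths of bounded length to a base point, and let $[g_x]\in\Gamma/Z$ be the class of this loop. Polterovich \cite{P} associated with $\phi$ the homogeneous quasi-morphism
$$
\widetilde\Phi(g):=\lim_{k\to\infty}\frac1k\int_M\phi([(g^k)_x])\,\mu
$$
on $\Diff_0(M,\mu)$. We call a homogeneous quasi-morphism $\psi$ \emph{Lipschitz} if $|\psi(g)|\le A\|g\|_p$ for some $A$. The proof of \cite[Theorem 1]{B} establishes this inequality for $\widetilde\Phi$.

\subsection{Main results}

\begin{thm*}\label{T:main}
Let $n\ge3$. There is a constant $C=C(M,p)$ such that
$$
D_p(g)\le\|g\|_p\le C\,D_p(g)\qquad\text{for all }g\in\G .
$$
Moreover, $\|g\|_1=D_1(g)$.
\end{thm*}

For $p>1$ the exact value of the norm is as follows.

\begin{thm*}\label{T:relax}
Let $n\ge3$ and $g\in\G$. Then $\|g\|_p$ is the infimum of the lengths of the generalized flows representing $g$.
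\end{thm*}

\begin{rem*}
For the cube and $p=2$, the inequality of Theorem \ref{T:main} is due to Schiffer and Zizza \cite{SZ}, who also treat all $p$ for permutations of subcubes and $BV$ flows. In the same case Theorem \ref{T:relax} is Shnirelman's approximation theorem \cite{Sh2}; see also \cite[Section 5]{AF}. We do not use these results, but we borrow from them the use of permutations of small cubes, generalized flows and networks of pipes. Both theorems fail for the $2$-disc, where the diameter is infinite \cite{ER}.
\end{rem*}

\subsection{Applications}

Our first application is a converse to \cite[Theorem 1]{B}.

\begin{thm*}\label{T:qm}
Let $n\ge3$. The map $\phi\mapsto\widetilde\Phi$ is an isomorphism from the space of homogeneous quasi-morphisms on $\Gamma/Z$ onto the space of Lipschitz homogeneous quasi-morphisms on $\Diff_0(M,\mu)$.
\end{thm*}

\begin{thm*}\label{T:diam}
Let $n\ge3$. The diameter of $(\Diff_0(M,\mu),{\bf d}_p)$ is finite if and only if $\Gamma$ is finite.
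\end{thm*}

\begin{rem*}
Finiteness for simply connected $M$ is often attributed to \cite{Sh1}, which treats the cube. It is stated without proof in \cite{ER} and recorded as a conjecture in \cite{Ma}. The other implication is proved in \cite{Ma} when $\Gamma$ is infinite modulo its center.
\end{rem*}

In \cite{B}, finite dimensional vector spaces are embedded into $\Diff_0(M,\mu)$. The lower bounds alone give more. Let $E_p$ be the space $C_c^\infty(0,1)$ with the $L^p$-norm.

\begin{thm*}\label{T:flat}
Suppose that $n\ge3$ and $\Gamma$ has an undistorted element of infinite order, or that $M$ is the unit $2$-disc. Then there is a bi-Lipschitz homomorphic embedding $E_p\to(\Diff_0(M,\mu),{\bf d}_p)$.
\end{thm*}

\begin{rem*}
Disjointly supported functions in $E_1$ generate an isometric copy of $\Z^\infty\subset\ell^1$. Hence Sapir's question in \cite{B}, whether $\Z^\infty$ embeds quasi-isometrically into the group of the disc, has a positive answer for $p=1$. We do not settle it for $p>1$.
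\end{rem*}

\section{Proofs}

Until the last subsection $n\ge3$. We write $\|g\|$ for $\|g\|_p$. In Sections \ref{S:cube} and \ref{S:global} we extend the norm continuously to measurable maps. In Sections \ref{S:short} and \ref{S:flows} we estimate the extension.

\subsection{Preliminaries}

For an open set $U$, let $G(U)$ be the group of end points of isotopies compactly supported in $U$. A \emph{field} is a smooth compactly supported divergence-free vector field $u$. Its flow is $\varphi_u^t$, and a \emph{potential} is a form $\beta$ with $d\beta=\iota_u\mu$. In an open box every field has a compactly supported potential.

The norm is symmetric and subadditive, and $\|hgh^{-1}\|\le\operatorname{Lip}(h)\|g\|$. So $\G$ and $G(U)$ are topological groups. Let $\widehat\G$ and $\widehat G(U)$ be their completions for the two-sided uniform structure. These are topological groups to which the norm extends. A continuous homomorphism from a dense subgroup into a complete group extends to the whole group.

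Let $\Aut(W)$ be the group of measure-preserving bijections of $W$ modulo null sets, with convergence in measure. It is complete. We use two standard facts: the permutations of dyadic subcubes are dense in $\Aut([0,1]^n)$, and
\begin{equation}\label{eq:gen}
\begin{gathered}
\text{if open sets $W_\alpha\subset W$ have connected union of full measure,}\\
\text{then the groups $\Aut(W_\alpha)$ generate a dense subgroup of $\Aut(W)$.}
\end{gathered}
\end{equation}

If isotopies $f_t,g_t$ have velocity fields $u_t,v_t$, then $f_t^{-1}g_t$ has velocity field $(f_t^{-1})_*(v_t-u_t)$. Hence
\begin{equation}\label{eq:stab}
\|f_1^{-1}g_1\|\le\sup_t\operatorname{Lip}(f_t^{-1})\int_0^1\|u_t-v_t\|_{L^p}\,dt .
\end{equation}

\begin{lem}\label{L:trotter}
If an isotopy $g_t$ has initial velocity $u$, then $(g_{s/m})^m\to\varphi^s_u$. Also, $g_1$ is a limit of products of flows of the velocity fields of $g_t$. Both limits hold in norm and uniformly along trajectories.

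Consequently, for a closed subgroup $H$, the fields whose flows lie in $H$ form a linear space $\mathfrak h$ which is $L^p$-closed among fields. It contains the initial velocity of every isotopy in $H$, and every isotopy with velocities in $\mathfrak h$ lies in $H$.
\end{lem}

\begin{proof}
In both cases the velocity fields of the concatenated paths converge uniformly. Apply \eqref{eq:stab} and Gronwall's lemma. For a sum $u+v$ take $g_t=\varphi_u^t\varphi_v^t$.
\end{proof}

\begin{lem}\label{L:pinch}
Let $B\subset\R\times\R^{n-1}$ be an open box containing $0$, with coordinates $(x,y)$, and let $K\subset B$ be compact. There are a compact $K'\subset B$ and a constant $C$ such that for all small $\delta>0$ and all $\e>0$ some $k\in G(B)$ satisfies
$$
\|k\|\le C\delta^{1/p},\qquad k(K)\subset K'\cap\big(\{|x|\ge\delta\}\cup\{|y|\le\e\}\big).
$$
\end{lem}

\begin{proof}
Let $K'$ be a closed box with $K\cup\{0\}$ in its interior. Let $\chi$ be smooth, odd and nondecreasing, with $\chi(s)=s$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. The vector field
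$$
\chi(x/r)\,\partial_x-\frac{\chi'(x/r)}{(n-1)r}\,y\cdot\partial_y
$$
has the potential $\frac1{n-1}\chi(x/r)\,\iota_{y\cdot\partial_y}dy$. Multiply the potential by a fixed cut-off equal to $1$ on $K'$. The resulting field has $L^p$-norm at most $Cr^{1/p-1}$. Let $k$ be its flow as the time $r$ runs from $r_0$ to $2\delta$. Then $\|k\|\le C\delta^{1/p}$, and $K$ stays in $K'$. The hyperplanes $x=\pm r/2$ move with the flow, and between them $y$ is multiplied by $(r_0/2\delta)^{1/(n-1)}$. Take $r_0$ small.
\end{proof}

\begin{lem}\label{L:arc}
Let $g_t$ be an isotopy in $G(\Omega)$, $\Omega\subset\R^n$, which is the identity near a compact set $A$. Let $\g\subset\Omega$ be a segment with end points in $A$. Then there are elements of $G(\Omega)$ of arbitrarily small norm which agree with $g_1$ near $A\cup\g$.
\end{lem}

\begin{proof}
Let $v_t$ be the pull-back by $g_t$ of the velocity field, and let $y$ be the coordinates normal to $\g$. The form $\iota_{v_t}\mu$ has degree $n-1\ge2$, so it restricts to zero on $\g$. The radial homotopy in $y$ therefore gives a potential $\beta_t$ near $\g$, with $|\beta_t|\le C|y|$, vanishing near $\g\cap A$. Let $\chi$ be a cut-off equal to $1$ near $0$. The fields with potentials $\chi(y/\e)\beta_t$ are bounded uniformly in $\e$, have supports of volume $O(\e^{n-1})$, and equal $v_t$ near $A\cup\g$. Push them forward by $g_t$ and integrate.
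\end{proof}

\subsection{The cube}\label{S:cube}

Let $Q=[0,1]^n$ and let $\Omega\supset Q$ be any concentric open cube.

\begin{prop}\label{P:cube}
There is a continuous homomorphism $\rho\colon\Aut(Q)\to\widehat G(\Omega)$ with bounded image such that $\rho(g)=g$ for $g\in G(\Int Q)$. Moreover, $G(\Int Q)$ is dense in $\Aut(Q)$.
\end{prop}

\begin{proof}
Let $\pi\colon\widehat G(\Omega)\to\Aut(\Omega)$ extend the inclusion, and let $\mathcal Q$ be the closure of $G(\Int Q)$ in $\widehat G(\Omega)$. A \emph{cell} of level $m$ is a dyadic cube of side $2^{-m}$. A \emph{domino} is a union of two cells with a common face. Levels are always taken large.

\textbf{1. Shears.} For small $\eta>0$ choose volume-preserving embeddings of $(\R/\ell_i\Z)\times[0,1]^{n-1}$ into $\Omega$, $1\le i\le n$, as follows. The image $T_i$ consists of $Q$ prolonged by $\eta$ at both ends in the $i$-th direction, with its standard coordinates, and a handle. We take the handles thin, so that $T_i\cap T_j=Q$, and parametrize them by Moser's theorem.

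For a smooth compactly supported function $f$ on the open cross-section, let $R_i(f)$ shift the circle over $y$ by $f(y)$. This is a homomorphism in $f$, and $\|R_i(f)\|\le C\|f\|_{L^p}$. So $R_i(f)\in\widehat G(\Omega)$ is defined for all $f\in L^p$. Call it \emph{dyadic} if $|f|\le\eta/4$ and, for some $m$, $f$ is constant on cells of level $m$ with values in $2^{-m}\Z$. Let $\Lambda$ be the group generated by those commutators of two dyadic shears which lie in $\mathcal Q$. Then $\pi(\Lambda)$ lies in the group $S$ of dyadic permutations of $Q$.

If the supports of bijections $a,b$ meet in $I$, then
\begin{equation}\label{eq:supp}
[a,b]\text{ is supported in }I\cup aI\cup bI .
\end{equation}
Take two rows of cells crossing in a cell $o$, and shift each by one cell. If $o$ and its two images lie in $Q$, then \eqref{eq:supp}, applied to the isotopies of smooth approximations, shows that the commutator lies in $\mathcal Q$. We call it a \emph{corner}. It projects to a $3$-cycle. These $3$-cycles generate the alternating group $A_m$ of the cells of level $m$. Since $S=\bigcup A_m$, we get $\pi(\Lambda)=S$. This also proves the last assertion of the proposition.

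\textbf{2. The kernel of $\Lambda\to S$ is central.} Let $\Phi$ be in the kernel. Write it as a word in the generators, with all shears of the same level. Smoothing their profiles within $\delta/4$ of the cell boundaries gives isotopies with end points $\Phi_\delta\to\Phi$.

Let $a\cup b\subset Q$ be a domino, and let $a',b'$ be its cells with the $\delta/2$-neighborhoods of their boundaries removed. During the isotopy, neighborhoods of $a'$ and $b'$ move by translations and return to their places. The space of pairs of disjoint translates of $a',b'$ in $\Omega$ is homotopy equivalent to $S^{n-1}$, so this loop contracts. Realize the loops of a contraction by a smooth family of isotopies $\Psi^s_t$ generated by cut-off translations, with $\Psi^0_t$ following the given loop and $\Psi^1_t=\Id$. The path $s\mapsto\Psi_1^s$, and our isotopy composed with $(\Psi^0_t)^{-1}$, are both the identity near $a'\cup b'$. Hence $\Phi_\delta$ is the end point of an isotopy which is the identity near $a'\cup b'$.

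Let $\g$ join the centers of $a$ and $b$. By Lemma \ref{L:arc} there is $l_\delta$ with $\|l_\delta\|\le\delta$ such that $l_\delta^{-1}\Phi_\delta$ is the identity on a neighborhood $N$ of $a'\cup\g\cup b'$. Given $w\in G(\Int(a\cup b))$, Lemma \ref{L:pinch} gives $k_\delta$ with $\|k_\delta\|\le C_w\delta^{1/p}$ such that $k_\delta wk_\delta^{-1}$ is supported in $N$. This element commutes with $l_\delta^{-1}\Phi_\delta$. Letting $\delta\to0$, we see that $w$ commutes with $\Phi$.

We now show by induction that the centralizer $H$ of $\Phi$ contains $G(\Int B)$ for each box $B\subset Q$ made of cells. Cut $B$ into two such boxes $B_1,B_2$, and choose a domino $D\subset B$ across the cut. Let $u$ be a field in $\Int B$. Lemma \ref{L:pinch} gives an arbitrarily small $k$ moving the support of a potential of $u$ into $\Int B_1\cup\Int D\cup\Int B_2$. By a partition of unity and Lemma \ref{L:trotter}, $k\varphi^t_uk^{-1}\in H$. Hence $\varphi^t_u\in H$. Thus $H\supset\mathcal Q\supset\Lambda$.

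\textbf{3. Splitting.} By Schur \cite{Sc}, the only nontrivial perfect central extension of an alternating group on at least $8$ letters is a double cover. In it, a lift of a product of $2j$ disjoint transpositions has square $1$ if and only if $j$ is even.

Let $\Lambda_m\subset\Lambda$ be the preimage of $A_m$. Then $[\Lambda_m,\Lambda_m]$ is a perfect central extension of $A_m$. Let $x\in[\Lambda_m,\Lambda_m]$ lift a double transposition. In $[\Lambda_{m+1},\Lambda_{m+1}]$ it lifts a product of $2^{n+1}$ disjoint transpositions, so $x^2=1$. Hence $[\Lambda_m,\Lambda_m]\cong A_m$, and $\pi\colon[\Lambda,\Lambda]\to S$ is an isomorphism. Let $\rho$ be its inverse.

\textbf{4. Continuity.} Let $h=2^{-m}$. A \emph{round} is a product of transpositions of the cells of $N$ dominoes of level $m$ with disjoint interiors. We claim that
\begin{equation}\label{eq:round}
\|\rho(\text{round})\|\le Ch\,(Nh^n)^{1/p}.
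\end{equation}
The alternating group of the cells of level $m+1$ in a domino is perfect. So $\rho$ of the transposition is a fixed product of commutators of words in the corners of that domino. By \eqref{eq:supp}, the smooth approximations of a corner do not change if we close up its two rows, without further crossings, within distance $Ch$. Thus $\rho$ of the transposition is a limit of end points of isotopies of speed at most $Ch$, supported within $Ch$ of the domino. Divide the dominoes into boundedly many families of mutually distant ones, and run each family simultaneously. This proves \eqref{eq:round}.

Every permutation of a grid $\{1,\dots,L\}^n$ is a product of at most $C_nL$ rounds \cite{ACG}. Hence $\rho(S)$ is bounded, and $\|\rho(\s)\|\le C\e$ if $\s$ preserves each dyadic cube of side $\e$.

Suppose next that $\s$ is supported in a union $E$ of cells of measure $\delta=2^{-jn}$. Decompose into rounds a permutation taking $E$ onto a dyadic cube, and omit the transpositions which involve no cell coming from $E$. By \eqref{eq:round} the result costs at most $C\delta^{1/p}$. It conjugates $\s$ to a permutation of that cube, which also costs at most $C\delta^{1/p}$. So $\|\rho(\s)\|\le C\delta^{1/p}$.

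For any $\e,\delta$, each $\s$ close enough to $\Id$ is a product of one permutation of each of these two kinds. Therefore $\rho$ is continuous, and extends to $\Aut(Q)$.

\textbf{5. Smooth maps.} The closed subgroup $\{x\in\mathcal Q:\rho\pi x=x\}$ contains $[\Lambda,\Lambda]$, and hence all commutators of elements of $\overline\Lambda$. For a function $\psi$ put $u^{ij}_\psi=(\partial_i\psi)\partial_j-(\partial_j\psi)\partial_i$. Such fields span all fields in $\Int Q$.

Let $z$ denote the coordinates other than $x_i,x_j$. Let $u,v$ generate the smooth shears of $T_i,T_j$ with compactly supported profiles $f_1(x_j)f_2(z)$ and $f_3(x_i)f_4(z)$. By \eqref{eq:supp} and dyadic approximation of the profiles, $[\varphi_u^s,\varphi^t_v]\in\overline\Lambda$ for small $s,t$. Apply Lemma \ref{L:trotter} to $H=\overline\Lambda$. We get $u-(\varphi^t_v)_*u\in\mathfrak h$, and so $[u,v]=u^{ij}_{f_1f_2f_3f_4}\in\mathfrak h$. These fields span a dense subspace. Hence $G(\Int Q)\subset\overline\Lambda$.

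Finally, let $\psi$ be radial and supported in a ball in $\Int Q$. For $l\ne i,j$, the half-turn of this ball in the $(x_j,x_l)$-plane extends to an element of $G(\Int Q)$ which reverses $u^{ij}_\psi$. So the flow of $u^{ij}_\psi$ consists of commutators. By mollification these fields also span a dense subspace, and Lemma \ref{L:trotter} finishes the proof.
\end{proof}

\subsection{From the cube to the manifold}\label{S:global}

Let $M_1$ be $M$ with a thin open collar of $\partial M$ removed, so $M_1=M$ if $M$ is closed. Let $\A$ be the group of $\Gamma$-equivariant measure-preserving bijections of $\widetilde M_1$ with bounded displacement. It contains the group $\G_1\subset\G$ given by isotopies supported in $\Int M_1$. A sequence in $\A$ converges \emph{boundedly} if it converges in measure with uniformly bounded displacements.

\begin{prop}\label{P:global}
The inclusion $\G_1\subset\G$ extends to a homomorphism $\rho\colon\A\to\widehat\G$ which is continuous for bounded convergence.
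\end{prop}

\begin{proof}
A \emph{chart cube} is the image $U$ of $\Int Q$ under an embedding of a neighborhood of $Q$ into $\Int M$ with constant Jacobian. We view $G(U)$ as a subgroup of $\G$. Call a connected open set $W$ \emph{tame} if there is a continuous homomorphism $\rho_W\colon\Aut(W)\to\widehat\G$ extending the inclusions of $G(U)$ for all chart cubes $U\subset W$. By \eqref{eq:gen} it is unique, hence compatible with restriction. Connected open subsets of chart cubes are tame by Proposition \ref{P:cube}.

\textbf{1. A fundamental domain.} Triangulate $M_1$ finely. For an interior $(n-1)$-face $e$, let $P_e$ be the union of the open face and the two adjacent open simplices. It lies in a chart cube. Let $M^\circ$ be the union of all $P_e$, and let $P$ be the union over a spanning tree of the dual graph.

We claim that $P$ is tame. A compact subset of $P$ can be pushed into one simplex by a smooth deformation of $P$, leaf by leaf. So it lies in a smooth open ball in $P$. Such a ball is volume-preservingly diffeomorphic to an open cube \cite{GS}. Thus $P$ is an increasing union of chart cubes.

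This defines $\rho_P(\s)$ for $\s$ compactly supported in the union of the open $n$-simplices. Such a $\s$ is a product of boundedly many elements of the same kind lying in the groups $\Aut(P_e)$, $P_e\subset P$, and they are close to $\Id$ if $\s$ is. Indeed, exchange the points which left a leaf simplex with those which entered it, by successive exchanges along the tree, and then remove the leaf. So $\rho_P$ is continuous and extends to $\Aut(P)$, with bounded image.

\textbf{2. Crossing a face.} Let $\Sigma_1,\Sigma_2,\dots$ be the interior faces not in the tree. The group $\F=\pi_1(M^\circ)$ is free on the dual generators $a_i$. Let $L(\F)$ be the group of measurable maps $P\to\F$ with finitely many values. Write $[\g;A]$ for the map equal to $\g$ on $A$ and to $1$ elsewhere. Fix a lift of $P$, and let $\alpha\in L(\F)$ act on it by $x\mapsto\alpha(x)^{-1}x$. Then $\A_\F:=L(\F)\rtimes\Aut(P)$ acts equivariantly on the universal cover of $M^\circ$, and contains the lifts of isotopies compactly supported in $M^\circ$. Likewise $\A=L(\Gamma)\rtimes\Aut(P)$. In $\A_\F$, bounded convergence means convergence in measure with all $\alpha$ taking values in one finite set.

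Choose disjoint solid tori $T_i\subset P\cup\Sigma_i$, each crossing $\Sigma_i$ in one meridian disc. Let $u_i$ be a field of flux one along the circles of $T_i$, nonzero exactly on $\Int T_i$. Fix $i$ and a small $t>0$. The flow $g_t$ of $u_i$ equals $\bar g_t[a_i;A_t]$ in $\A_\F$, where $\bar g_t\in\Aut(P)$ and $A_t$ is the open set of points which cross $\Sigma_i$ before time $t$. The set $A_t$ has measure $t$. Both $A_t$ and $P\setminus\overline{A_t}$ are connected, and $g_t$ maps them into $P$. Put
$$
w_t:=\rho_P(\bar g_t)^{-1}g_t\in\widehat\G .
$$
Let $U$ be a chart cube in one of these two sets and let $f\in G(U)$. Then $g_tfg_t^{-1}\in G(g_tU)$ equals $\rho_P(\bar g_tf\bar g_t^{-1})$, so $w_t$ commutes with $f$. By \eqref{eq:gen}, $w_t$ commutes with $\rho_P(\s)$ whenever $\s$ preserves $A_t$. For a set $A$ of measure $t$ we may therefore define
$$
w_i(A):=\rho_P(\s)\,w_t\,\rho_P(\s)^{-1},\qquad\text{where }\s A_t=A .
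$$

The identity $g_{s+t}=g_sg_t$ gives $w_i(A_{s+t})=w_i(\bar g_t^{-1}A_s)\,w_i(A_t)$. Now $\Aut(P)$ is transitive on pairs of disjoint sets of given measures. Hence $w_i(A\sqcup B)=w_i(A)w_i(B)$ for all small disjoint sets, and $w_i$ extends additively to all sets. Choosing $\s$ supported in $A\cup A_t$ shows that $w_i(A)\to1$ as $\mu(A)\to0$.

By \eqref{eq:gen}, $\rho_P(\bar g_t)$ is a limit of end points of isotopies supported in $T_i\cap P$. So the elements $w_t$ belonging to different tori commute. By transitivity and additivity, $w_i(A)$ and $w_j(B)$ commute whenever $A\cap B=\emptyset$. Consequently $\rho_P$ and $[a_i;A]\mapsto w_i(A)$ define a homomorphism $\rho_\F\colon\A_\F\to\widehat\G$, continuous for bounded convergence.

\textbf{3. Flows in $M^\circ$.} Consider the fields $u$ in $M^\circ$ with $\rho_\F(\varphi^t_u)=\varphi^t_u$ for all $t$. They form a linear space, because the limits in Lemma \ref{L:trotter} are bounded. It contains the $u_i$ by construction.

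We have $\rho_\F=\rho_{P_e}$ on $\Aut(P_e)$. This is clear for faces of the tree. For $e=\Sigma_i$ it holds on the two simplices. It also holds on a small chart cube $g_tU$ straddling $\Sigma_i$, where $U\subset P\cap T_i$, by conjugation with $g_t$. Now use \eqref{eq:gen}.

So our space contains all fields with a potential supported in some $P_e$. The classes of the $u_i$ span $H^{n-1}_c(M^\circ)\cong H_1(M^\circ;\R)$. Hence it contains all fields in $M^\circ$.

\textbf{4. Relations.} The kernel of $\F\to\Gamma$ is normally generated by the meridians $r$ of the interior $(n-2)$-simplices. Surround a meridian by a solid torus $T\subset M^\circ$ lying in a chart cube $U$. Let $h_k$ rotate the circles of $T$ by the fraction $\chi_k$ of a full turn, where the cut-offs $\chi_k$ equal $1$ on sets exhausting the cross-section. Then $h_k\to\Id$ in $\Aut(U)$, so $h_k\to1$ in $\widehat\G$. In $\A_\F$ the $h_k$ converge boundedly to a conjugate of $[r;T]$. By Step 3, $\rho_\F[r;T]=1$. Since $T$ may have any small volume, $\rho_\F[r;A]=1$ for all $A$. So $\rho_\F$ descends to a boundedly continuous homomorphism $\rho$ on $\A$.

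For a chart cube $U\subset\Int M_1$, the set $U\cap M^\circ$ is connected and has full measure in $U$. By Step 3 and \eqref{eq:gen}, $\rho=\rho_U$ on $\Aut(U)$. The argument of Step 3, now in $\Int M_1$, gives $\rho(g)=g$ for all flows. By Lemma \ref{L:trotter} this holds for all $g\in\G_1$.
\end{proof}

\subsection{Short displacements}\label{S:short}

Rescale $\mu$ so that $\mu(M_1)=1$. This multiplies norms, displacements and lengths by the same factor. A \emph{position} is a bounded random point of $\widetilde M_1$, on a standard nonatomic probability space, whose projection has law $\mu$. If the projections of positions $X,Y$ are isomorphisms of measure spaces, then $Y=fX$ for a unique $f\in\A$, and we put $\dist(X,Y):=\|\rho(f)\|$.

Any position is a uniform limit of such invertible ones: modify it within the pieces of a fine partition. By Proposition \ref{P:global}, $\dist$ extends by continuity to a pseudo-metric on all positions, and
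$$
\dist(X,fX)=\|\rho(f)\|\qquad(f\in\A).
$$
The number $\dist(X,Y)$ depends only on the law of $(X,Y)$ modulo $\Gamma$. Indeed, two pairs with the same law become uniformly close after an isomorphism of probability spaces and a random deck transformation. So we may enlarge the probability space freely.

Fix a compact set $K\subset\Int M_1$. In this subsection and the next, any two positions that we compare are equal unless both lie over $K$.

\begin{lem}\label{L:short}
There is a bounded nondecreasing function $\omega$, with $\omega(\delta)\to0$ as $\delta\to0$, such that for all small $\tau$
$$
d(X,Y)\le\tau\ \text{ and }\ \E\,d(X,Y)\le\delta\tau\quad\Longrightarrow\quad\dist(X,Y)\le\tau\,\omega(\delta).
$$
\end{lem}

\begin{proof}
Let $h=A\tau$, where $A$ is a large constant chosen below.

\textbf{1. A network.} Take a maximal $h$-separated set in $K$. Move its points $p_i$ one at a time by at most $h/10$, so that in normal coordinates each avoids the $ch$-neighborhoods of the affine spans of up to three earlier points within distance $20h$. This is possible for a small constant $c$, since $n\ge3$ and there are boundedly many such spans. Call $i,j$ \emph{adjacent} if $0<d(p_i,p_j)\le3h$, and join adjacent points by geodesics. The angles between these edges are bounded below. Edges and vertices which are not incident are at least $c'h$ apart.

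Take balls $B_i$ of radius $c_1h$ about the $p_i$ and tubes of radius $c_2h$ about the edges, with constants $c_2\ll c_1\ll c'$. Let $N_i$ be the union of $B_i$ and the halves of the tubes next to it. For adjacent $i,j$ the sets $N_i,N_j$ meet only along the middle disc of their tube. Otherwise they are at least $c_2h$ apart.

Let the \emph{cell} $C_i$ consist of $N_i$ and those $x\notin\bigcup N_j$ for which $i$ is the first index with $d(x,p_i)\le1.1h$. The cells cover $K$, and $C_i$ lies within $1.6h$ of $p_i$. For large $A$, distinct cells within distance $\tau$ of each other are adjacent. For $s\le1$ the $sh$-neighborhood of $\partial C_i$ has volume at most $Csh^n$.

\textbf{2. Moves within cells.} Suppose that positions $X,X'$ are equal or lie in the same lift of a cell. Then
\begin{equation}\label{eq:cell}
\dist(X,X')\le h\,\omega_0\big(\E\,d(X,X')/h\big),
\end{equation}
with $\omega_0$ bounded and tending to $0$ at $0$. To see this we may assume $X'=\prod f_i\,X$ with $f_i\in\Aut(C_i)$. Put each $C_i$ in a cube of side $Ch$ in a fixed finite atlas of volume-preserving charts. Divide these cubes into boundedly many families with disjoint doubles. Running the isotopies of a family simultaneously gives the bound $Ch(\sum h^n\nu_i^p)^{1/p}$, where $\nu_i$ is the norm which Proposition \ref{P:cube} assigns to the rescaled $f_i$. The $\nu_i$ are bounded, and $\nu_i$ is small if the mean displacement of the rescaled $f_i$ is small. Markov's inequality gives \eqref{eq:cell}.

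\textbf{3. Moves between cells.} Let $q_{ij}$ be the probability that $X$ lies over $C_i$ and $Y$ over $C_j$. Then $\sum_jq_{ij}=\sum_jq_{ji}$. By the boundary estimate, $q_{ij}\le Ch^n/A$ for $i\neq j$, and $\sum_{i\ne j}q_{ij}\le\delta/s+Cs$. With $s=\sqrt\delta$ this sum is at most $C\sqrt\delta$.

Fix bump functions $b_i$ of integral one in $B_i$. For each ordered adjacent pair choose a smooth vector field $W_{ij}$ in the union of $B_i$, $B_j$ and their tube, with $\dv W_{ij}=b_i-b_j$ and $|W_{ij}|\le Ch^{1-n}$. To obtain it, pull back a bump $(n-1)$-form of integral one from the middle disc, cut it off inside the two balls, and correct the divergence there. Use disjoint bump forms for $W_{ij}$ and $W_{ji}$.

The field $W=\sum q_{ij}W_{ij}$ is divergence-free, with $|W|\le Ch/A$ and $\int|W|\le Ch\sqrt\delta$. For large $A$ a trajectory crosses at most one middle disc in unit time. So $\varphi=\varphi^1_W$ takes a set $E_{ij}\subset C_i$ of measure exactly $q_{ij}$ into $C_j$, for all $i,j$.

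Construct a position $X'$ which lies in $E_{ij}$, near $X$, on the event defining $q_{ij}$. We can keep $X'=X$ outside the cells, and also when $i=j$ and $X\in E_{ii}$. Then $X'\ne X$ with probability at most $C\sqrt\delta$. Inequality \eqref{eq:cell} applies to the pairs $(X,X')$ and $(\varphi X',Y)$, whose mean distances are at most $Ch\sqrt\delta$. Finally, $\dist(X',\varphi X')\le\|W\|_{L^p}\le Ch\,\delta^{1/(2p)}$.
\end{proof}

\subsection{Generalized flows of bounded speed}\label{S:flows}

\begin{prop}\label{P:flow}
Let $X_t$ be positions forming a random path of uniformly bounded speed, at rest outside a compact subset of $\Int K$. Then
$$
\dist(X_0,X_1)\le\int_0^1(\E|\dot X_t|^p)^{1/p}dt .
$$
\end{prop}

\begin{proof}
\textbf{1. The infinitesimal cost.} Let $\T=\R/\Z$. A \emph{velocity} is a bounded measurable map $v(x,\theta)\in T_xM$ on $M_1\times\T$, supported over a compact subset of $\Int K$, whose $\theta$-average is weakly divergence-free. Apply de Rham's regularization \cite[\S15]{dR} to the forms $\iota_{v(\cdot,\theta)}\mu$ and then convolve in $\theta$. This approximates $v$ in $L^p$ by smooth velocities bounded by $C\sup|v|$.

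For smooth $v$, the vector field $\hat v=v-\big(\int_0^\theta\dv v(x,s)\,ds\big)\partial_\theta$ preserves the volume of $M_1\times\T$. Let $X$ be a position and let $\theta$ be uniform and independent of it. Let $X^v_\tau$ be the first component of $\varphi^\tau_{\hat v}(X,\theta)$, and put
$$
\Theta(v):=\limsup_{\tau\to0}\tau^{-1}\dist(X,X^v_\tau).
$$
By Lemma \ref{L:short}, $\Theta$ is uniformly $L^1$-continuous on uniformly bounded sets. So it extends to all velocities with the same property. The lemma also gives the following comparison. Suppose that $|v|\le L$, and that $Y_\tau$ are positions with $d(X,Y_\tau)\le L\tau$ and $\limsup\tau^{-1}\E\,d\big(Y_\tau,\exp(\tau v(X,\theta))\big)\le\delta$. Then
\begin{equation}\label{eq:comp}
\big|\limsup\tau^{-1}\dist(X,Y_\tau)-\Theta(v)\big|\le\omega_L(\delta),\qquad\lim_{\delta\to0}\omega_L(\delta)=0 .
\end{equation}

By Lemma \ref{L:short}, $t\mapsto X_t$ is Lipschitz for $\dist$. For almost every $t$ we can write $\dot X_t=v_t(X_t,\theta)$ with $\theta$ uniform and independent of $X_t$. Since $\E f(X_t)$ is constant for every smooth function $f$ on $M$, $v_t$ is a velocity. By \eqref{eq:comp},
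\begin{equation}\label{eq:int}
\dist(X_0,X_1)\le\int_0^1\Theta(v_t)\,dt .
\end{equation}
It remains to prove that $\Theta(v)\le\|v\|_{L^p}$. By continuity we may assume that $v$ is independent of $\theta$ on each of $m$ intervals partitioning $\T$. We use induction on $m$. For $m=1$ the smooth approximations are fields on $M_1$, and the claim is clear.

\textbf{2. Merging two intervals.} Let $I$ be the union of two neighboring intervals. Write $v=\bar v+a(x)b(\theta)$, where $\bar v$ is a velocity with $m-1$ intervals and $b$ has mean zero and is supported in $I$. By continuity we may assume the following: $\bar v$ is smooth in $x$; $b$ is smooth and vanishes near $\partial I$; and $a$ is supported in finitely many disjoint volume-preserving charts, in each of which $a=\chi(x)\partial_1$ with $\chi$ smooth and compactly supported.

Identify $I$ affinely with a circle of length one, and let $B$ be a periodic primitive of $b$ on it. For small $\tau$ put $\lambda=\tau^2$. In each chart let $u=(\partial_2\psi)\partial_1-(\partial_1\psi)\partial_2$, where $\psi=\lambda\chi(x)B(x_2/\lambda)$. Then
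$$
u=a(x)\,b(x_2/\lambda)+O(\lambda),
$$
and $x_2/\lambda$ changes at a bounded rate along $u$.

If $\theta\in I$ and $X$ lies in a cube of the $\lambda$-grid meeting the support of $\chi$, exchange $\theta$ with the fractional part of $X_2/\lambda$. Otherwise change nothing. The resulting pair $(X',\theta')$ has the same law as $(X,\theta)$, and $\dist(X,X')\le C\lambda$.

Let $\Psi^t$ act by $\varphi^t_u$ on $M_1\times I$ and trivially elsewhere. Let $\bar v_\e$ be the mollification of $\bar v$ in $\theta$ at scale $\e$. For $0\le t\le\tau$ put
$$
(Y_t,\theta_t):=\varphi^t_{\widehat{\bar v_\e}}\,\Psi^t(X',\theta').
$$
These pairs again have the product law. Write $\dot Y_t=w_t(Y_t,\theta_t)$. For $\tau$ small in terms of $\e$, the velocities $w_t$ are bounded independently of $\e$ and have two properties.
\begin{itemize}
\item Outside an event of probability $O(\e)$ we have $\dot Y_t=v(X,\theta)+O_\e(\tau)$ in local coordinates. Indeed, $\bar v(X,\theta')=\bar v(X,\theta)$, and for $\theta\in I$ the phase $x_2/\lambda$ starts at $\theta$.
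\item If $\theta_t$ is more than $2\e$ from the end points of the $m-1$ intervals, then $\dot Y_t$ depends only on $Y_t$ and on the interval containing $\theta_t$. Indeed, along the backward trajectory $\bar v_\e$ is independent of $\theta$.
\end{itemize}

By the second property, $w_t$ is $O(\e)$-close in $L^1$ to its average over the $m-1$ intervals. This average is a velocity of no greater $L^p$-norm. By induction and the first property,
$$
\Theta(w_t)\le\|w_t\|_{L^p}+o(1)\le\|v\|_{L^p}+o(1),
$$
uniformly in $t$, as $\tau\to0$ and then $\e\to0$. By \eqref{eq:int}, $\dist(X,Y_\tau)\le\tau(\|v\|_{L^p}+o(1))$. The first property and \eqref{eq:comp} now give $\Theta(v)\le\|v\|_{L^p}$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

Fix a small $\e>0$. Let $M_0$ be the complement of a collar of $\partial M$, so thin that there is a $(1+\e)$-Lipschitz retraction $M\to M_0$ and that a given isotopy is supported in $M_0$. Choose $K$ and $M_1$ with $M_0\subset\Int K$. We bound $\|\rho(f)\|$ for every $f\in\A$ supported over $M_0$. Put $d_x=d(x,fx)$.

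\textbf{1. Random paths.} We use the standard pencil of curves; compare \cite{He}. Choose measurably a shortest path from $x$ to $fx$, parametrized by $[0,d_x]$, and retract it to a path $c_x$ over $M_0$. Fix vector fields $E_1,\dots,E_N$ spanning $TM$ and pointing strictly inward along $\partial M$, and hence along $\partial M_0$. Let $\Phi_\xi$ be the time-one flow of $\sum\xi_kE_k$. For $\xi$ uniform in $[0,1]^N$ put
$$
\g_x(s):=\Phi_{\e r(s)\xi}(c_x(s)),\qquad r(s):=\min(s,d_x-s,1).
$$
This path joins $x$ to $fx$ over $M_0$ with speed at most $1+C\e\le2$. If $d_x=0$, take the constant path.

The map $\xi\mapsto\Phi_\xi(y)$ is a submersion near $0$, uniformly in $y$. So $\g_x(s)$ lies within $Cr$ of $c_x(s)$ and has density at most $C_\e r^{-n}$. For a function $\psi\ge0$ on $M$, the expectation $\E\psi(\g_x(s))$ is therefore at most $C_\e$ times the average of $\psi$ over a ball of radius $Cr(s)$ about $x$ or about $fx$, or over $M$ when $r(s)=1$.

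Let $X$ be a position and $\g=\g_X$. With $\mathcal M$ denoting the Hardy--Littlewood maximal operator, we obtain
$$
\E\int_\g\psi\,d\ell\le C_\e\int_M d_x\big(\mathcal M\psi(x)+\mathcal M\psi(fx)\big)\mu\le C_{\e,p}\,D_p(f)\,\|\psi\|_{L^{p'}},
$$
because the dual exponent $p'$ exceeds $1$. Averages over balls of a fixed radius are bounded on $L^1$, so the left side is also at most $C_\e\sup d_x\,\|\psi\|_{L^1}$. Hence it equals $\int F\psi\,\mu$ for a bounded Borel function $F\geq0$ with $\|F\|_{L^p}\le C_{\e,p}D_p(f)$.

Fix $R\ge2$ and reparametrize $\g$ by $[0,1]$: it first waits at $X$, and then travels with speed $R(F+d_X)$, arriving at time $1$. The journey takes time at most $2/R$. Moreover,
\begin{equation}\label{eq:occ}
\int_0^1\operatorname{law}(\g(t))\,dt\le(1+R^{-1})\mu\le2\mu
\end{equation}
on $M_1$, and
\begin{equation}\label{eq:action}
J:=\E\int_0^1|\dot\g|^pdt=R^{p-1}\,\E\int_\g(F+d_X)^{p-1}d\ell\le C_{\e,p}R^{p-1}D_p(f)^p .
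\end{equation}
For $p=1$ we have the better bound $J\le(1+C\e)D_1(f)$.

\textbf{2. Three generalized flows.} Call a particle a \emph{mover} with probability $\frac16$, independently of $X$. Let $Y=fX$ for movers and $Y=X$ otherwise. Moving six disjoint independent classes in turn gives $\|\rho(f)\|\le6\dist(X,Y)$.

Give each mover an independent uniform $s\in[0,1]$. In the first flow it is at $\g(\max(s+t-1,0))$ at time $t$. By \eqref{eq:occ} the movers have density $m_t\le\frac16(1+2)=\frac12$. Let $j_t$ be their flux. The density $1-m_t$ solves the continuity equation with the bounded vector field $-j_t/(1-m_t)$. By the superposition principle \cite[Theorem 8.2.1]{AGS}, it is the time-$t$ marginal of a measure on the integral curves of this field. Let the other particles follow these curves.

Since $m_t\le1-m_t$, Jensen's inequality shows that they contribute no more to $\E|\dot X_t|^p$ than the movers do. Nothing moves before time $1-2/R$. So this flow takes $X$ to a position $X'$ and has length at most $\frac2R(J/3)^{1/p}$.

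In the second flow only movers move. Each completes $\g$ and continues along a new random path $\g'=\g_{fX}$ up to $\g'(s)$. This takes unit time. Modulo $\Gamma$ the paths $\g$ and $\g'$ have the same law, so the density of the movers is constant in time. This flow takes $X'$ to a position $Y'$ and has length $(J/6)^{1/p}$.

Finally, $(Y,Y')$ has the same law modulo $\Gamma$ as $(X,X')$, so the third flow is a reversed copy of the first. All speeds are bounded, and Proposition \ref{P:flow} gives
$$
\|\rho(f)\|\le6^{1-1/p}(1+8/R)\,J^{1/p}.
$$
With $R=2$ and $\e$ fixed, \eqref{eq:action} yields
\begin{equation}\label{eq:sharp}
\|\rho(f)\|\le C(M,p)\,D_p(f).
\end{equation}
Apply this to $f=g\in\G_1$. For $p=1$ let instead $R\to\infty$ and $\e\to0$. \qed

\subsection{Proof of Theorem \ref{T:relax}}

An isotopy defines a generalized flow of the same length. Conversely, let $X_t$ represent $g$ and have finite length. If $\partial M\ne\emptyset$, conjugate by an embedding $M\to\Int M$ which has constant Jacobian and is $C^\infty$-close to $\Id$, and leave the remaining fluid at rest. This changes the length little, and also $\|g\|$, by \eqref{eq:stab}. So we may assume that all motion takes place over a compact subset of $\Int M_0$. We may also assume that $X_0$ is bounded.

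By \eqref{eq:sharp}, $\dist(X,Y)\le C(\E\,d(X,Y)^p)^{1/p}$ for positions which agree outside $M_0$. Hence $\dist$ extends to their $L^p$-limits, and $t\mapsto X_t$ is absolutely continuous for it.

Almost every $t$ is a Lebesgue point of $s\mapsto|\dot X_s|\in L^p$ at which $\dot X_t$ exists almost surely and equals $v(X_t,\theta)$, with $v\in L^p$ of divergence-free average. Let $v'$ be a smooth velocity supported over $M_0$ and close to $v$ in $L^p$. Let $Y_\tau$ be obtained from $(X_t,\theta)$ by the flow of $\hat v'$. Then $d(X_{t+\tau},Y_\tau)/\tau$ tends almost surely to $|v-v'|(X_t,\theta)$, and its $p$-th power is uniformly integrable. Thus
$$
\limsup_{\tau\to0}\tau^{-1}\dist(X_t,X_{t+\tau})\le\|v'\|_{L^p}+C\|v-v'\|_{L^p}.
$$
Let $v'\to v$ and integrate in $t$. \qed

\subsection{Proof of Theorem \ref{T:qm}}

As in \cite{B}, $|\phi([g_x])|\le C(d(x,gx)+1)$ for each lift $g$, so $\widetilde\Phi$ is Lipschitz. On a positive rotation of a solid torus around a loop $\g$, its value is a positive multiple of $\phi(\g)$. So the map is injective.

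Let $\psi$ be a Lipschitz homogeneous quasi-morphism with defect $\Delta$, pulled back to $\G$. For all $k\ge1$,
$$
|\psi(g)-\psi(h)|\le\big(\Delta+A\|g^kh^{-k}\|\big)/k .
$$
Since powers are continuous in $\widehat\G$, $\psi$ extends to a continuous Lipschitz homogeneous quasi-morphism on $\widehat\G$. Pull it back to $\A=L(\Gamma)\rtimes\Aut(P)$. It vanishes on $\Aut(P)$, whose image is bounded.

A homogeneous quasi-morphism is conjugation invariant and is additive on commuting elements. So $\psi[\g;A]$ depends only on $\g$ and $\mu(A)$, and is additive and continuous in $\mu(A)$. Thus $\psi[\g;A]=-\mu(A)\phi(\g)$, where $\phi(\g):=-\psi[\g;P]$ is a homogeneous quasi-morphism on $\Gamma$. It follows that
$$
\Big|\psi(\s\alpha)-\int_P\phi(\alpha(x)^{-1})\,\mu\Big|\le\Delta .
$$
If $g=\s\alpha\in\G_1$, then $\alpha(x)^{-1}$ is the class of the trajectory of $x$ closed up inside $P$. Homogenizing gives $\psi=\widetilde\Phi$ on $\G_1$. By injectivity $\phi$ does not depend on $M_1$, once the rescaling of $\mu$ is undone. So $\psi=\widetilde\Phi$ on $\G$. For $z\in Z$ we get $\phi(z)=\psi(z)=0$, and hence $\phi$ descends to $\Gamma/Z$. \qed

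\subsection{Proof of Theorem \ref{T:diam}}

If $\Gamma$ is finite, then $\widetilde M$ is compact and $D_p$ is bounded. Apply Theorem \ref{T:main}.

Conversely, take small disjoint balls $B,B'$. As in \cite{BK}, push $B$ around the generators of $\Gamma$ by isotopies supported away from $B'$. Composing them gives, for each $\g\in\Gamma$, an element $g_\g\in\G$ which acts as $\g$ on a fixed lift of $B$ and trivially over $B'$. For $z\in Z$, in terms of the word norm,
$$
D_p(zg_\g)\ge c(|z\g|+|z|)-C\ge c|\g|-C .
$$
This is unbounded if $\Gamma$ is infinite. \qed

\subsection{Proof of Theorem \ref{T:flat}}

Let $n\ge3$. Take a thin solid torus $(\R/\ell\Z)\times[0,1]^{n-1}$, embedded with constant Jacobian around an undistorted loop. Fix a bump function $\chi$, and let $g_f$ shift the circle over $y$ by $f(y_1)\chi(y_2,\dots,y_{n-1})$. Then $f\mapsto g_f$ is a homomorphism and $\|g_f\|\le C\|f\|_{L^p}$. The lifted circles are uniformly bi-Lipschitz lines in $\widetilde M$, so $D_p(g_f)\ge c\|f\|_{L^p}$.

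For $z\in Z\setminus\{1\}$, the function $d(x,zx)$ on $M$ is $2$-Lipschitz and bounded below by a positive constant independent of $z$. So its maximum and minimum are comparable. Since $zg_f=z$ outside the torus, we get $D_p(g_f)\le D_p(z)+D_p(zg_f)\le CD_p(zg_f)$. The lower bound thus holds for all lifts.

For the disc, let $g_f$ rotate the circle of radius $r\in(\frac12,\frac34)$ by the angle $f(4r-2)$. The upper bound is as before. For the lower bound we use the angle estimate of \cite{GL,B}. Let $|x|=r$ and $|y|<\frac14$. The total change of the argument of $g_t(x)-g_t(y)$ is the same for all isotopies to $g_f$, because the group is contractible. Its absolute value is at least $c|f(4r-2)|$. Take any such isotopy, with velocity field $u_t$, and integrate over $y$:
$$
|f(4|x|-2)|\le C\int_0^1\!\!\int_{|y|\le1}\frac{|u_t(g_tx)|+|u_t(y)|}{|g_tx-y|}\,dy\,dt .
$$
The kernel $1/|y|$ is locally integrable. Minkowski's and Young's inequalities give $\|f\|_{L^p}\le C\int_0^1\|u_t\|_{L^p}\,dt$. \qed

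\end{document}
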